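\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\E}{\mathbf E}\newcommand{\Prob}{\mathbf P}
\newcommand{\bG}{\mathbf G}\newcommand{\bR}{\mathbf R}\newcommand{\bY}{\mathbf Y}
\newcommand{\cG}{\mathcal G}\newcommand{\hG}{\widehat{\mathcal G}}
\newcommand{\cR}{\mathcal R}\newcommand{\hR}{\widehat{\mathcal R}}
\newcommand{\cC}{\mathcal C}\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}\newcommand{\cT}{\mathcal T}\newcommand{\cD}{\mathcal D}
\newcommand{\h}{\mathfrak h}\newcommand{\ii}{\mathrm i}
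\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\Div}{Div}

\title[Wigner--Dyson statistics on random flat bundles]{Wigner--Dyson statistics of the Laplacian on random flat bundles over a closed manifold with a generic metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed manifold whose fundamental group surjects onto a nonabelian free group, for instance an orientable surface of genus at least two. We twist the Laplacian by a flat bundle of rank $n$ whose holonomies along the free generators are independent Haar elements of $\mathrm O(n)$, $\mathrm U(n)$ or $\mathrm{Sp}(n/2)$. For a generic metric in any conformal class, and in particular for generic surfaces of variable negative curvature, we prove that the eigenvalues obey the Bohigas--Giannoni--Schmit prediction at the scale of the mean spacing. At almost every fixed energy of the limiting spectrum, they converge as $n\to+\infty$ to the sine process of the GOE, GUE or GSE. The level spacing distribution of a single typical bundle converges to the Gaudin--Mehta law.

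No trace formula is used. The main new ingredient is that Dirichlet-to-Neumann maps are Zariski dense among symmetric operators, which rules out hidden symmetries for generic metrics.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Spectral statistics and chaos}
Bohigas, Giannoni and Schmit \cite{BGS} conjectured that the eigenvalues of a generic quantum system with a chaotic classical limit, rescaled to have mean spacing one, look like the bulk eigenvalues of a large Gaussian matrix. The predicted limit is one of three stationary point processes $\mathrm{Sine}_\beta$, with $\beta=1$ (GOE), $\beta=2$ (GUE) or $\beta=4$ (GSE) according to the behavior under time reversal. The basic example is the Laplacian of a closed negatively curved surface. Genericity matters: isometries split the spectrum, and arithmetic surfaces have anomalous fluctuations \cite{LS}.

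The conjecture can be tested at two levels. The number variance in windows containing many eigenvalues is a \emph{mesoscopic} quantity, and trace formulas give access to it. Level repulsion and the spacing distribution are \emph{microscopic}. They involve times of the order of the Heisenberg time, where sums over closed geodesics cannot be controlled.

\subsection{Random surfaces and random bundles}
The conjecture is open for any given surface, and recent work studies ensembles. In constant curvature, Rudnick \cite{Ru} obtained the GOE number variance for Weil--Petersson random surfaces. Naud \cite{Na} obtained the GOE and GUE variances for twisted Laplacians on random covers, that is, on random flat bundles with permutation holonomy. See also \cite{RW,Ma,MM}, and \cite{KT} for polynomial eigenvalue rigidity. Moy \cite{Moy}, whose paper is our starting point, treated random covers in variable negative curvature. There the degree first tends to infinity, and one then considers windows of width at least $C/\log\lambda$ around a large frequency $\lambda$. Smooth statistics for random perturbations of Anosov systems are studied in \cite{Moy2}. All these results are mesoscopic.

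Microscopic universality is known for related matrix models. Examples are sums of randomly rotated matrices \cite{CL} and, very recently, random regular graphs of fixed degree \cite{OA,HHW} and polynomials in Wigner matrices \cite{GHW}. The papers \cite{HHW,GHW} use the characterization of $\mathrm{Sine}_\beta$ by loop equations due to Bourgade and Huang \cite{BH}.

Here we prove microscopic universality for Laplacians of generic metrics, in every dimension and in all three symmetry classes.

\subsection{Main results}

\subsubsection{The model}
Let $X$ be a closed connected manifold of dimension $d\ge2$. Let $\Sigma_1,\dots,\Sigma_r$, with $r\ge2$, be disjoint, connected, two-sided closed hypersurfaces whose complement is connected. Such a system exists as soon as $\pi_1(X)$ surjects onto the free group $F_r$. This covers orientable surfaces of genus at least two, and a finite cover of every closed hyperbolic $3$-manifold \cite{Ag}. Recording the crossings of a loop with the $\Sigma_j$ defines a surjection $\pi_1(X)\to F_r$, and we denote by $\widehat X$ the associated cover.

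Let $U_1,\dots,U_r$ be independent Haar distributed elements of
\[\mathrm O(n)\ \ (\beta=1),\qquad \mathrm U(n)\ \ (\beta=2),\qquad\text{or}\qquad \mathrm{Sp}(n/2)\subset\mathrm U(n)\ \ (\beta=4).\]
They define a unitary representation of $\pi_1(X)$. Given a metric $g$, we get a twisted Laplacian $\Delta_U$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. When $\beta=4$ the eigenvalues come in Kramers doublets. In the statements we then list one eigenvalue per doublet and set $N=n/2$; otherwise $N=n$. As $n\to+\infty$, the measure $N^{-1}\sum_k\delta_{\lambda_k}$ converges to the density of states of the Laplacian $\widehat\Delta$ of $\widehat X$.

\subsubsection{Convergence to the sine process}
\begin{thm}\label{main}
In every conformal class on $X$ there is a residual set of smooth metrics for which the following holds.
\begin{enumerate}[\normalfont(i)]
\item The spectrum of $\widehat\Delta$ is an unbounded, locally finite union of closed intervals of positive length. It contains an open set $\Omega$, whose complement in the spectrum has zero Lebesgue measure, on which the density of states has a positive real-analytic density $\rho$.
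\item For every $E\in\Omega$ and $\beta\in\{1,2,4\}$, the point process
\[\sum_k\delta_{N\rho(E)(\lambda_k-E)}\]
converges in distribution, for the vague topology, to $\mathrm{Sine}_\beta$ with intensity one.
\end{enumerate}
\end{thm}

Negative curvature is an open condition, so the theorem applies to generic negatively curved metrics. No average over the energy is taken. The set $\Omega$ consists of the \emph{regular} energies of Definition \ref{def:reg}, and (ii) holds at a regular energy of any metric, generic or not.

\subsubsection{The level spacings of an individual bundle}
Let $p_\beta$ be the Gaudin--Mehta law, that is, the law of a typical gap of $\mathrm{Sine}_\beta$.
\begin{cor}\label{spacing}
For the metrics of Theorem \ref{main}, every compact interval $I\subset\Omega$ of positive length and every bounded continuous function $h$,
\[\frac1{\#\{k:\lambda_k\in I\}}\sum_{\lambda_k\in I}h\big(N\rho(\lambda_k)(\lambda_{k+1}-\lambda_k)\big)\longrightarrow\int h\,\mathrm dp_\beta\quad\text{in probability}.\]
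\end{cor}

\begin{rem}
Some assumption on the metric is needed. Suppose that $X$ is the double of a planar surface and that the $\Sigma_j$ are doubles of arcs. The reflection then commutes with every $\Delta_U$, and the spectrum splits into two symmetry classes.
\end{rem}

\subsection{Outline of the proof}
We cut $X$ along the $\Sigma_j$. The metric then enters only through the Dirichlet-to-Neumann map $\Lambda$ of the resulting piece, and the Green function of $\widehat X$ solves a fixed point equation in which $\Lambda$ is a parameter. The linearization of this equation is invertible at almost every energy, by Privalov's theorem. A second transfer operator $\cT$ governs products of a retarded and an advanced Green function. It always has the eigenvalue $1$, because flux is conserved. Any further fixed vector would be a hidden symmetry.

\subsubsection{Excluding hidden symmetries}
Nothing is explicit in variable curvature, and the Dirichlet-to-Neumann maps form a very thin subset of the symmetric operators. We show that this subset is nevertheless Zariski dense: an analytic function which vanishes on the maps of all nearby metrics vanishes identically (Proposition \ref{zariski}). The proof extracts the singularity of the Green function from the higher order terms of the Born series. This allows us to replace $\Lambda$ by a generic finite matrix, for which the simplicity of the eigenvalue $1$ is a question of linear algebra. The result is in the spirit of Uhlenbeck's generic simplicity theorem \cite{Uh}, but for continuous spectrum. The finite dimensional step is related to the irreducibility of matrix pencils \cite{KV}.

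\subsubsection{From the Green function to the loop equations}
One integration by parts formula for the Haar measure, of the type used by Pastur and Vasilchuk \cite{PV}, is applied three times. It gives a local law down to the mean spacing, then quantum unique ergodicity for the eigenfunctions near $E$, and finally the loop equations. We conclude by \cite{BH}. This sequence of steps follows the scheme of Guionnet, Huang and Wang \cite{GHW} for polynomials in Wigner matrices.

\subsection{What is not proved}
The original conjecture concerns one operator at high energy, and it remains open. Our limit is the large rank limit at a fixed, arbitrarily large energy. The holonomy is Haar distributed and factors through a free group. We do not treat the permutation holonomies of \cite{Na,Moy}, for which the continuous symmetry used here is missing. We also do not exclude singular continuous spectrum of $\widehat\Delta$ on the closed null set outside $\Omega$.

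\subsection{Notations}
We write $\C_+$ for the upper half-plane, $A^\top$ for the transpose, $\im A=(A-A^*)/2\ii$, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Bold letters such as $\bG$ denote operators on $\h\otimes\C^n$, where $\h$ is the boundary space defined below. We write $\tr_n$ for the partial trace over $\C^n$ divided by $n$, $\tr$ for the trace on $\h$, and $\Tr$ for other unnormalized traces. Constants implied by $\lesssim$ may depend on the metric and on $E$, but not on $n$ or $U$.

\subsection{Organization of the paper}
\begin{itemize}
\item In \S\ref{sec:dtn} we reduce the problem to the boundary.
\item In \S\ref{sec:tree} we study the Green function of $\widehat X$.
\item In \S\ref{sec:generic} we prove that almost every energy of a generic metric is regular.
\item In \S\ref{sec:local} and \S\ref{sec:que} we prove the local law and quantum unique ergodicity.
\item In \S\ref{sec:loop} we derive the loop equations and conclude.
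\end{itemize}

\section{Twisted Laplacians and the Dirichlet-to-Neumann map}\label{sec:dtn}

\subsection{Conformal changes}
Fix a metric $g_0$ with positive Laplacian $\Delta_0$. For $g=\theta g_0$ put $\omega=\theta^{(d-2)/4}$ and $V=-\omega^{-1}\Delta_0\omega$. Multiplication by $\omega$ conjugates $\Delta_g$ to $H=\theta^{-1}(\Delta_0+V)$ on $L^2(\theta\,\mathrm dv_0)$, and likewise for covers and twists. We work with $H$, so the eigenvalue equation is
\begin{equation}\label{pde}(\Delta_0+V-z\theta)u=0.\end{equation}

\begin{lem}\label{conf}
Let $E>0$ and $q_1,\dots,q_m\in C^\infty(X,\R)$. For small $t\in\R^m$ there are conformal factors $\theta_t$, tending to $\theta$ in $C^\infty$ as $t\to0$, such that $V_t-E\theta_t=V-E\theta+\sum t_iq_i$.
\end{lem}
\begin{proof}
For $d=2$ this is explicit. In general, the derivative of $V-E\theta$ in the direction $\theta\varphi$ is $-\theta(\frac{d-2}4\Delta_g+E)\varphi$, which is invertible. Apply the implicit function theorem in H\"older spaces, then elliptic regularity.
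\end{proof}

\subsection{The cut manifold}
Let $Y$ be $X$ cut along the $\Sigma_j$. Its boundary components, or \emph{ports}, are indexed by $e\in\{\pm1,\dots,\pm r\}$, the ports $\pm j$ being the two sides of $\Sigma_j$. Let $\h_{\pm j}=H^{1/2}(\Sigma_j)$, with norm $\|(1+\Delta_{\Sigma_j})^{1/4}f\|_{L^2}$. Let $\h=\bigoplus_e\h_e$, with projections $P_e$. We write $A_{ef}=P_eAP_f$, and $\hat e$ for the set of ports other than $e$.

For $z$ outside the Dirichlet spectrum of $Y$, let $\mathcal P(z)f$ be the solution of \eqref{pde} with boundary value $f$. Let $\Lambda(z)f$ be its outward normal derivative, identified with an element of $\h$ by duality. The following facts are classical. The operator $\Lambda(z)$ is holomorphic in $z$, symmetric, and real for real $z$. We have $\im\Lambda(z)=-\im z\,\mathcal P^*\mathcal P$. The operator $\Lambda-1$ is pseudodifferential of order $-1$, hence compact. The operators
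\[K=\sum_{e\ne f}\Lambda_{ef},\qquad J_e=[P_e,\Lambda]=-J_e^\top\]
are smoothing.

Put $D_j=\Lambda_{jj}+\Lambda_{-j,-j}$, which is invertible for nonreal $z$. We call $E>0$ \emph{admissible} if it is not a Dirichlet eigenvalue and all $D_j(E)$ are invertible. By analytic Fredholm theory, this excludes a closed countable set. For admissible $E$ we put $Q=\mathcal P(E)^*\mathcal P(E)$.

Let $(f_\alpha)_{\alpha\ge1}$ be a real orthonormal basis of $\h$ made of eigenfunctions of the ports, ordered by eigenvalue. Smoothing operators are those whose matrix decays rapidly. Put $S=\operatorname{diag}(\alpha^{-4})$. An operator $\mathbf A$ on $\h\otimes\C^n$ has $n\times n$ blocks $\mathbf A_{\alpha\beta}$, and we set
\[|\mathbf A|_\infty=\sum_{\alpha,\beta}\|\mathbf A_{\alpha\beta}\|,\qquad|\mathbf A|_2=\sum_{\alpha,\beta}\|\mathbf A_{\alpha\beta}\|_2 .\]
Note that $J_e=SJ_e'S$ with $J_e'$ smoothing.

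\subsection{The boundary Green function}
The twisted operator $H_U$ acts on functions $Y\to\C^n$ whose boundary value $\tau u$ lies in
\[\mathcal V=\{f\in\h\otimes\C^n:\ f_{-j}=U_jf_j\text{ for all }j\}.\]
Until \S\ref{sec:end}, the $\lambda_k$ are counted with their full multiplicity. Let $\psi_k$ be orthonormal eigenfunctions and $\phi_k=\tau\psi_k$. Set
\[\bG(z)=\tau(H_U-z)^{-1}\tau^*=\sum_k\frac{\phi_k\phi_k^*}{\lambda_k-z},\qquad\cG(z)=\tr_n\bG(z).\]
Thus $\bG h$ is the unique $f\in\mathcal V$ with $\Lambda f-h\perp\mathcal V$. In particular
\begin{equation}\label{glue}
\bG_{-j,\bullet}=U_j\bG_{j,\bullet},\qquad(\Lambda\bG-1)_{j,\bullet}+U_j^*(\Lambda\bG-1)_{-j,\bullet}=0,
\end{equation}
and similarly for columns. Taking partial traces gives
\begin{equation}\label{lin}
\cG_{ee}=\cG_{-e,-e},\qquad(\Lambda\cG)_{ee}+(\Lambda\cG)_{-e,-e}=1 .
\end{equation}
For $\beta=1$ let $\mathsf M^\vee$ be the transpose of an $n\times n$ matrix $\mathsf M$, and for $\beta=4$ let it be the symplectic transpose. In both cases $U_j^\vee=U_j^{-1}$, so
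\begin{equation}\label{rev}(\bG_{\alpha\gamma})^\vee=\bG_{\gamma\alpha}.\end{equation}

Let $\bG_0$ be defined like $\bG$, with $\Lambda-K$ in place of $\Lambda$. Its nonzero port blocks are $D_j^{-1}$ and $D_j^{-1}\otimes U_j^{\pm1}$. Put
\[\bR=\bG-\bG_0=-\bG_0K\bG_0+\bG_0K\bG K\bG_0,\qquad\cR=\tr_n\bR,\]
and
\[\mu(z)=\tr(S\im\cG(z)S)=\frac{\im z}n\sum_k\frac{\|S\phi_k\|^2}{|\lambda_k-z|^2}.\]

\begin{lem}\label{bounds}
Let $z$ be near an admissible energy $E$, with $\eta=\im z>0$.
\begin{enumerate}[\normalfont(i)]
\item For $\mathbf A\in\{\bR,\bG S,S\bG\}$ we have $|\mathbf A|_\infty\lesssim\eta^{-1}$ and $|\mathbf A|_2^2\lesssim n(1+\mu)/\eta$.
\item $\|\partial_z\cR\|_2\lesssim(1+\mu)/\eta$.
\item If $\lambda_k$ is near $E$, then $\|S^{-m}\phi_k\|\lesssim_m1\lesssim\|S\phi_k\|$ for every $m$. In particular $\#\{k:|\lambda_k-z|\le2\eta\}\lesssim n\eta\mu$.
\end{enumerate}
\end{lem}
\begin{proof}
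By the trace theorem, $\tau(H_U+1)^{-1/2}$ is bounded uniformly in $U$. Hence $\|\bG\|\lesssim\eta^{-1}$, and for any function $\varphi$,
\begin{equation}\label{hs}
\|\tau\varphi(H_U)\tau^*S\|_2^2\lesssim\sum_k(1+\lambda_k)|\varphi(\lambda_k)|^2\|S\phi_k\|^2,\qquad\sum_k\frac{\|S\phi_k\|^2}{1+\lambda_k}\lesssim n .
\end{equation}
Since
\begin{equation}\label{weight}\frac{1+\lambda}{|\lambda-z|^2}\lesssim\frac1{|\lambda-z|^2}+\frac1{1+\lambda},\end{equation}
we get $\|\bG S\|_2^2\lesssim n(1+\mu/\eta)$. The operators $D_j^{-1}$ are pseudodifferential of order $0$. So $|\bG_0S|_\infty\lesssim1$, and the blocks of $\bG_0KS^{-1}$ and $S^{-1}K\bG_0$ decay rapidly. The formula for $\bR$ now gives (i). It also gives (ii), because the trace norm of $S\partial_z\bG S$ is at most $n\mu/\eta$.

For (iii), use $\phi_k=-\bG_0K\phi_k$ at $z=\lambda_k$, together with $1=\|\mathcal P\phi_k\|\lesssim\|\phi_k\|\lesssim1$.
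\end{proof}

\section{The Green function of the free cover}\label{sec:tree}

\subsection{The fixed point equation}
The cover $\widehat X$ is a tree of copies of $Y$. Fix one copy. For $z\in\C_+$, let $M_e(z)$ be the Dirichlet-to-Neumann map of the branch attached at its port $e$, and let $M=\bigoplus_eM_e$. Let $\hG(z)$ be the boundary Green function of $\widehat X$ on the ports of this copy. The port $e$ separates a branch of type $e$ from a branch of type $-e$, so
\begin{equation}\label{dyson}\hG=(\Lambda+M)^{-1},\qquad\hG_{ee}^{-1}=M_e+M_{-e}.\end{equation}
We write this as $\Psi(\Lambda,M)=0$, where
\[\Psi(\Lambda,M)_{-e}=M_e+M_{-e}-\big[((\Lambda+M)^{-1})_{ee}\big]^{-1}.\]
Let $\cG^{(e)}=((\Lambda+M)_{\hat e\hat e})^{-1}$. It is the Green function of a branch with a Dirichlet condition at its root. By the Schur complement formula,
\begin{equation}\label{schur}
M_{-e}=\Lambda_{ee}-\Lambda_{e\hat e}\,\cG^{(e)}\Lambda_{\hat ee},\qquad B_{\hat ee}:=\hG_{\hat ee}\hG_{ee}^{-1}=-\cG^{(e)}\Lambda_{\hat ee}.
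\end{equation}
The trace class operator $B_{fe}$ sends the value at the port $e$ of a wave entering through $e$ to its value at the port $f$. On families $Z=(Z_e)$ of bounded operators we define two compact maps
\[(\cL Z)_{-e}=\sum_{f\ne e}B_{fe}^\top Z_fB_{fe},\qquad(\cT Z)_{-e}=\sum_{f\neq e}B_{fe}^*Z_fB_{fe}.\]
Differentiation gives $\partial_M\Psi=1-\cL$. When $\Lambda$ is real, put $T=-\im M$. The imaginary parts of \eqref{dyson} then give
\begin{equation}\label{flux}\cC:=\im\hG=\hG^*T\hG,\qquad\cT T=T.\end{equation}

\subsection{Stable and regular energies}
\begin{defi}\label{def:reg}
An admissible energy $E$ is \emph{stable} if $M$ and $\hG$ extend holomorphically to a neighborhood of $E$ and $1-\cL$ is invertible at $E$. It is \emph{regular} if moreover $T\ne0$ and $1$ is an algebraically simple eigenvalue of $\cT$. We denote by $\Omega$ the set of regular energies.
\end{defi}

At a stable energy, the implicit function theorem gives a holomorphic solution $M(\Lambda')$ of $\Psi(\Lambda',M)=0$, for $\Lambda'$ in a ball around $\Lambda(E)$. We use it to define $B$, $\cT$ and $T$ for such $\Lambda'$.

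On $Y$, the resolvent of $\widehat X$ differs from the Dirichlet resolvent by $\mathcal P(z)\hG(z)\mathcal P(\bar z)^*$. So on the stable set the density of states is absolutely continuous, with analytic density
\begin{equation}\label{dos}\rho=\pi^{-1}\tr(Q\cC).\end{equation}
This density is positive exactly when $T\ne0$.

\begin{lem}\label{stable}
\begin{enumerate}[\normalfont(i)]
\item For every metric, almost every $E>0$ is stable.
\item The stable pairs $(g,E)$ form an open set, on which $M$ is locally given by the implicit solution.
\item If $E$ is stable and $\Lambda'$ is real, symmetric and close to $\Lambda(E)$, then $T(\Lambda')\ge0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) If $H'$ is self-adjoint and $A$ is Hilbert--Schmidt, then $A(H'-z)^{-1}A^*$ has nontangential limits in norm almost everywhere \cite[\S6.1]{Ya}. By elliptic regularity, the trace on the ports of $Y$ composed with a bounded spectral projection is Hilbert--Schmidt. The rest of the spectrum contributes a holomorphic term. Thus $\hG$ and the $\cG^{(e)}$ have nontangential limits almost everywhere. By \eqref{schur} so does $M$, and so does $B$ in trace norm. The identities \eqref{dyson} pass to the limit.

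The map $\cL$ is trace class on Hilbert--Schmidt families, and these contain its fixed vectors. For $z\in\C_+$ it has no fixed vector. Indeed, $\cL^RZ$ is a sum of terms $B_\gamma^\top Z_fB_\gamma$ over the paths $\gamma$ of length $R$ in a branch, where $B_\gamma$ is the product of the $B$'s along $\gamma$. For $h\in\h_e$ the vectors $B_\gamma h$ are traces of an $H^1$ solution, so $\sum_\gamma\|B_\gamma h\|^2\to0$. Hence $\cL^RZ\to0$ weakly.

So $\det(1-\cL(z))$ is holomorphic and nonzero on $\C_+$. By the Luzin--Privalov uniqueness theorem, its nontangential limits are nonzero almost everywhere. At such a point the implicit solution $M(\Lambda(z))$ is defined. It equals $M(z)$ near the vertex of an angle, hence on a half-disc.

(ii) Fix a small $\eta>0$. The operator $M(z)$ is continuous in $(g,z)$ for $z$ near $E+\ii\eta$. So for nearby metrics it equals the implicit solution near that point, hence on a half-disc.

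(iii) Consider the convex open set of $\Lambda'$ in the ball such that $\im\Lambda'\le-\varepsilon$ for some $\varepsilon>0$. The sum of the forms $\Lambda'$ over the pieces of a branch is then strictly dissipative. Eliminating the interior ports gives a solution $M^\circ(\Lambda')$ of $\Psi=0$ which is holomorphic and satisfies $\im M^\circ\le0$. For $z\in\C_+$ near $E$, we have $M^\circ(\Lambda(z)-\ii\varepsilon)\to M(z)$ as $\varepsilon\to0$. So $M^\circ$ equals the implicit solution on an open subset, hence on the whole convex set. Real operators lie in the closure of this set.
\end{proof}

\subsection{Stability of the equation}
For an operator $\cG$ on $\h$, define
\[\cD_e(\cG)=[P_e,\cG]+\cG J_e\cG .\]
If $\cG$ is invertible, then $\cD_e(\cG)=-\cG[P_e,\cG^{-1}-\Lambda]\cG$. So $\hG$ satisfies $\cD_e(\hG)=0$, and it satisfies \eqref{lin} by \eqref{dyson}.

\begin{lem}\label{stab}
Let $E$ be stable and $z$ near $E$. If $\cG$ is close enough to $\hG(z)$ in operator norm and satisfies \eqref{lin}, then $\|\cG-\hG(z)\|\lesssim\delta:=\max_e\|\cD_e(\cG)\|$.
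\end{lem}
\begin{proof}
We have $\cG^{-1}-\Lambda=M'+\mathcal O(\delta)$ with $M'$ block diagonal. Then \eqref{lin} reads $(M'_e+M'_{-e})\cG_{ee}=1+\mathcal O(\delta)$, so $\Psi(\Lambda,M')=\mathcal O(\delta)$. Since $\partial_M\Psi$ is invertible, $M'=M+\mathcal O(\delta)$.
\end{proof}

\begin{cor}\label{nonzero}
Let $E$ be stable with $T\neq0$, and put $\cG_s=\hG(E)+(s-\ii)\cC$ for $s\in\C$. Then $\cD_e(\cG_s)=(s^2+1)\,\cC J_e\cC$, and $\cC J_e\cC\ne0$ for some $e$.
\end{cor}
\begin{proof}
Both $\cG_\ii=\hG$ and its complex conjugate $\cG_{-\ii}$ satisfy \eqref{lin} and $\cD_e=0$. So every $\cG_s$ satisfies \eqref{lin}, and the quadratic polynomial $\cD_e(\cG_s)$ has the stated form. If it vanished for all $e$, Lemma \ref{stab} would fail for $s$ near $\ii$.
\end{proof}

\section{Almost every energy of a generic metric is regular}\label{sec:generic}

\subsection{Zariski density of Dirichlet-to-Neumann maps}
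Fix an admissible $E$. In this subsection a \emph{solution} is a solution of \eqref{pde} with $z=E$. Let $G(y,y')$ be the Dirichlet Green function of $Y$ at energy $E$.

\begin{lem}\label{sing}
Let $u$ be a solution on a connected neighborhood of $y'$. If $u\,G(\cdot,y')$ extends smoothly across $y'$, then $u=0$. The same holds for any local fundamental solution $G$.
\end{lem}
\begin{proof}
If $u\ne0$, it vanishes to finite order at $y'$ \cite{Ar}. In normal coordinates its leading Taylor term is a nonzero homogeneous harmonic polynomial $h$. The leading term of $uG$ is a nonzero multiple of $h(y)|y|^{2-d}$, or of $h(y)\log|y|$ if $d=2$. This is not a polynomial, since $|y|^2$ does not divide a nonzero harmonic polynomial.
\end{proof}

Let $\mathcal K$ be the Banach space of real symmetric compact operators on $\h$. For $q\in C_c^\infty(\mathring Y,\R)$, let $\Lambda_q$ be the Dirichlet-to-Neumann map at energy $E$ when $V$ is replaced by $V+q$.

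\begin{prop}\label{zariski}
Let $F$ be an analytic function near $\Lambda=\Lambda(E)$ in $\Lambda+\mathcal K$. Assume that $F(\Lambda_q)=0$ for all small $q$ in each finite dimensional subspace of $C_c^\infty(\mathring Y,\R)$. Then $F$ vanishes near $\Lambda$.
\end{prop}
\begin{proof}
Let $p_y\in\h$ represent the functional $f\mapsto(\mathcal Pf)(y)$. It is a solution in $y$. By unique continuation, the $p_y$ with $y$ in any open set span a dense subspace of $\h$. The Born series reads
\[\Lambda_q-\Lambda=\sum_{l\ge1}(-1)^{l-1}\int q(y_1)\cdots q(y_l)\,G(y_1,y_2)\cdots G(y_{l-1},y_l)\;p_{y_1}p_{y_l}^\top\,\mathrm dy .\]
Suppose that the first nonzero Taylor term of $F$ has degree $k\ge1$, and view it as a symmetric multilinear form $F_k$. Choose $k$ small balls $O_i\subset\mathring Y$ with disjoint closures, and distinct points $y_i,y_i'\in O_i$. Take $q=\sum_i(t_iq_i+t_i'q_i')$, where $q_i,q_i'$ are bump functions around $y_i,y_i'$. The coefficient of $\prod t_it_i'$ in $F(\Lambda_q)$ vanishes. Let the bumps shrink to Dirac masses. We find that a finite sum vanishes. It is indexed by the partitions of the $2k$ points into $m\ge k$ chains, each chain contributing one term of the Born series as an argument of $F_m$.

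Green functions between different balls are smooth. So this identity has the form
\begin{equation}\label{born}\sum_{I\subset\{1,\dots,k\}}\Phi_I\prod_{i\in I}G(y_i,y_i')=0,\end{equation}
with $\Phi_I$ smooth on $\prod(O_i\times O_i)$. Consider a partition in which $y_i$ and $y_i'$ are adjacent for every $i$. All its chains have at least two points, and there are at least $k$ of them, so they are exactly the pairs $\{y_i,y_i'\}$. Therefore the top coefficient $\Phi=\Phi_{\{1,\dots,k\}}$ is a nonzero multiple of
\[F_k\big(p_{y_1}p_{y_1'}^\top+p_{y_1'}p_{y_1}^\top,\ \dots,\ p_{y_k}p_{y_k'}^\top+p_{y_k'}p_{y_k}^\top\big).\]
It is a solution in each variable.

Fix the points $y_i'$. We claim that in any identity \eqref{born} whose top coefficient is a solution in each $y_i$, this coefficient vanishes. We argue by induction on $k$, the case $k=0$ being trivial. The function $G(\cdot,y_k')$ is a classical conormal distribution at $y_k'$. So for smooth $u$, the product $uG(\cdot,y_k')$ is smooth if and only if $\sigma(u)=0$ for all $\sigma$ in a certain family of functionals. These are the values of the homogeneous terms of the symbol, and each is a finite combination of derivatives of $u$ at $y_k'$. By \eqref{born}, the function $\sum_{I\ni k}\Phi_I\prod_{i\in I\setminus k}G(y_i,y_i')$ of $y_k$ is annihilated by every $\sigma$. This is an identity of the same form in $k-1$ variables, with top coefficient $\sigma(\Phi)$. By induction $\sigma(\Phi)=0$ for every $\sigma$. Lemma \ref{sing} gives $\Phi=0$, which proves the claim.

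The operators $p_yp_{y'}^\top+p_{y'}p_y^\top$ with $y,y'\in O_i$ span a dense subspace of $\mathcal K$. Hence $F_k=0$, a contradiction.
\end{proof}

\subsection{Generic operators have no hidden symmetry}
\begin{lem}\label{finite}
Let $E$ be stable with $T\ne0$. There are $\Lambda'\in\Lambda(E)+\mathcal K$, arbitrarily close to $\Lambda(E)$, for which $1$ is an algebraically simple eigenvalue of $\cT$.
\end{lem}
\begin{proof}
Since $\Lambda-1$ is compact, we may assume that $\Lambda'-1$ is supported on a subspace $\bigoplus_e\C^k$, defined over $\R$ and identical on the ports $\pm j$. By \eqref{schur}, $M-1$ and $B$ are then supported on it too. We are thus in finite dimension, and we may take for $\Lambda'$ a generic real symmetric matrix.

Let $\mathcal S_j=\C^k\oplus\C^k$ be the space of Cauchy data on $\Sigma_j$. A vector $f$ has data $(f_j,(\Lambda'f)_j)$ at the port $j$ and $(f_{-j},-(\Lambda'f)_{-j})$ at the port $-j$. For generic $\Lambda'$, the data on the positive ports determine $f$. The data on the negative ports are then their image under a symplectic map $\Theta$ of $\mathcal S=\bigoplus_j\mathcal S_j$. The map $\Lambda'\mapsto\Theta$ is birational onto $\mathrm{Sp}(\mathcal S)$, as $\Lambda'$ is a generating function of $\Theta$.

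Let $\pi_1$ be the projection onto $\mathcal S_1$. We claim that for generic $\Theta$, the maps $\Theta$ and $\pi_1$ have no common nontrivial invariant subspace. By Burnside's theorem this condition is Zariski open, so one example suffices. Take $\Theta$ with simple spectrum, so that it has finitely many invariant subspaces. If every conjugate of $\Theta$ failed, then by irreducibility of the variety $\mathrm{Sp}(\mathcal S)$, one of these subspaces would be invariant under all conjugates of $1-2\pi_1$. As $r\ge2$, this symplectic involution is not central. Its conjugates therefore generate $\mathrm{Sp}(\mathcal S)$, which acts irreducibly. The claim follows.

Now let $\mathfrak n_e\subset\C^k$ be subspaces with $B_{fe}\mathfrak n_e\subset\mathfrak n_{-f}$ for all $f\ne e$. Put
\[\mathcal W_j=\{(h,-M_jh):h\in\mathfrak n_{-j}\}\oplus\{(h,M_{-j}h):h\in\mathfrak n_j\},\qquad\mathcal W=\bigoplus_j\mathcal W_j .\]
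The first sum is direct because $M_j+M_{-j}$ is invertible. The vectors $\hG P_e\hG_{ee}^{-1}h$, with $h\in\mathfrak n_e$, span a space of dimension $\sum_e\dim\mathfrak n_e=\dim\mathcal W$. Their Cauchy data lie in $\mathcal W$, both on the positive and on the negative ports. Hence $\Theta\mathcal W=\mathcal W$. Also $\pi_1\mathcal W\subset\mathcal W$. So $\mathcal W$ is trivial, and the $\mathfrak n_e$ are all zero or all equal to $\C^k$.

This says that the completely positive map $\cT$ is irreducible. By the Perron--Frobenius theorem of \cite{EHK}, its spectral radius is a simple eigenvalue, with positive definite left and right eigenvectors. In particular it is algebraically simple. We have $\cT T=T$ with $T\ne0$, and $T\ge0$ by Lemma \ref{stable}. Pairing $T$ with the left eigenvector shows that the spectral radius is $1$.
\end{proof}

\begin{thm}\label{generic}
For a residual set of metrics in the conformal class, $\Omega$ is open and has full Lebesgue measure in the spectrum of $\widehat\Delta$.
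\end{thm}
\begin{proof}
Let $E$ be stable with $T\ne0$. For $\Lambda'\in\Lambda(E)+\mathcal K$ near $\Lambda(E)$, let $p(t;\Lambda')$ be the characteristic polynomial of $\cT$ on the spectral subspace that continues the eigenvalue $1$. The function $F(\Lambda')=\partial_tp(1;\Lambda')$ is analytic. Since $1$ remains an eigenvalue, $F$ vanishes exactly when this eigenvalue is not simple. By Lemma \ref{finite}, $F$ does not vanish identically.

For fixed $E$, consider the metrics for which $E$ is stable with $T\neq0$, but not regular. They form a locally closed set. It has empty interior by Lemma \ref{conf} and Proposition \ref{zariski}, so it is nowhere dense. Remove these sets for all rational $E>0$.

Take a remaining metric and an interval of stable energies. If $T$ vanishes identically there, the interval misses the spectrum. Otherwise the zeros of $T$ are isolated. Away from them, $F(\Lambda(E))$ is locally analytic in $E$ and nonzero at rational points, so its zeros are isolated as well. We conclude by Lemma \ref{stable}(i).
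\end{proof}

\subsection{Absence of degenerate bands}
The algebra $C_r^*(F_r)$ has no nontrivial projection, and projections in its matrix algebras have integer trace \cite{PiV}. It follows that the spectrum of $\widehat\Delta$ is a locally finite union of closed intervals, which may be points \cite{BS}. The next result is used only for Theorem \ref{main}(i).

\begin{prop}\label{flat}
For a residual set of metrics in the conformal class, the spectrum of $\widehat\Delta$ has no isolated point.
\end{prop}
\begin{proof}
The point $0$ is not in the spectrum, since $F_r$ is not amenable. Fix rationals $0<a<b$. The metrics whose spectrum meets $[a,b]$ in a single interior point form a locally closed set. Suppose that it contains a neighborhood of $g$. Let $E$ be the isolated eigenvalue for $g$, and $\Pi$ its projection.

For small $q$ in a finite dimensional space, the spectrum of $H+q/\theta$ on $\widehat X$ near $E$ is again a single point. Indeed, after adding a small multiple of $\theta$ to $q$, we may assume that it contains $E$. By Lemma \ref{conf}, the equation at energy $E$ is then that of a nearby metric. So its $L^2$ kernel has the von Neumann dimension of $\Pi$, which is that of the whole spectral subspace near $E$.

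Second order perturbation theory now shows that $\langle q\psi,R\,q\psi'\rangle=0$ for all real orthogonal $\psi,\psi'\in\operatorname{Ran}\Pi$, where $R$ is the reduced resolvent. Polarize in $q$, and take Dirac masses at two points $y,y'$ of a small ball. The kernel of $R$ is a fundamental solution up to a smooth term. We find that $\Phi(y,y')G(y,y')$ is smooth, where
\[\Phi(y,y')=\sum_{\gamma\in F_r}\big(\psi(\gamma y)\psi'(\gamma y')+\psi'(\gamma y)\psi(\gamma y')\big).\]
By Lemma \ref{sing}, $\Phi=0$.

For a real combination $\ell$ of evaluations in the ball, define $A_\ell\psi=(\ell(\psi\circ\gamma))_\gamma\in\ell^2(F_r)$. We have shown that $A_\ell$ preserves orthogonality, so $A_\ell^*A_\ell=c(\ell)\Pi$ for a quadratic form $c\ge0$. The range of $\Pi$ is infinite dimensional, and it restricts injectively to the ball. So there are two $c$-orthonormal functionals $\ell,\ell'$. The operator $\Pi$ is a smooth compactly supported function of $\widehat\Delta$, so $A_\ell A_\ell^*$, $A_{\ell'}A_{\ell'}^*$ and $\mathcal J=A_\ell A_{\ell'}^*$ lie in $C_r^*(F_r)$. The first two are nonzero projections, hence equal to $1$. Then $\mathcal J$ is real, unitary and skew-adjoint, and $(1+\ii\mathcal J)/2$ is a nontrivial projection. This is a contradiction.
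\end{proof}

\section{The local law}\label{sec:local}

From now on the metric is arbitrary and $E$ is a fixed regular energy.

\subsection{Integration by parts}
Let $\kappa=1,0,-1$ for $\beta=1,2,4$. Let $(\xi_a)$ be a basis of the Lie algebra of the holonomy group. We take it orthonormal for $\Tr(\xi^*\xi')$ if $\beta=2$, and for half this form otherwise. Then
\begin{equation}\label{casimir}
\sum_a\xi_a^*\mathsf M\xi_a=\Tr\mathsf M-\kappa\mathsf M^\vee,\qquad
\sum_a\Tr(\xi_a\mathsf M)\Tr(\xi_a^*\mathsf N)=\Tr(\mathsf M\mathsf N)-\kappa^2\Tr(\mathsf M\mathsf N^\vee),
\end{equation}
and $\sum_a|\Tr(\xi_a\mathsf M)|^2\le2\|\mathsf M\|_2^2$.

Fix a port $e$. Replacing $\mathcal V$ by $\exp(tP_e\otimes\xi_a)\mathcal V$ multiplies $U_{|e|}$ on one side by a fixed group element, so it preserves the Haar measure. Let $\partial_a$ be the generator of this flow. Conjugating $\Lambda$ instead of moving $\mathcal V$, we find
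\begin{equation}\label{deriv}
\partial_a\bG=[P_e\xi_a,\bG]+\bG J_e\xi_a\bG,\qquad\partial_a\bG_0=[P_e\xi_a,\bG_0].
\end{equation}
For smooth functions $\mathbf A$ and $F$ of $U$, put $\Div\mathbf A=\frac1n\sum_a\tr_n(\xi_a^*\partial_a\mathbf A)$. Then
\begin{equation}\label{ibp}
\E[F\Div\mathbf A]=-\frac1n\sum_a\E\big[\partial_aF\,\tr_n(\xi_a^*\mathbf A)\big].
\end{equation}
By \eqref{casimir}, with $\vee$ acting on each block, a term $[P_e\xi_a,\mathbf A]$ in a derivative contributes $(1-\frac\kappa n)[P_e,\tr_n\mathbf A]$ to the divergence. A term $\mathbf A\xi_a\mathbf B$ contributes
\begin{equation}\label{rule}\tr_n\mathbf A\,\tr_n\mathbf B-\frac\kappa n\tr_n(\mathbf A^\vee\mathbf B).\end{equation}

If $\mu(z)\lesssim1$, then Lemma \ref{bounds} and \eqref{deriv} give
\begin{equation}\label{grad}
\sum_a\|\tr_n(\xi_a^*\bR)\|_2^2\lesssim\frac1{n\eta},\qquad
\sum_a\big(\|\partial_a\cR\|_2^2+\|\partial_a\cG\|^2\big)\lesssim\frac1{n\eta^3}.
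\end{equation}
For instance, the term $\bG J_e\xi_a\bG$ contributes $\lesssim n^{-2}|\bG S|_\infty^2|S\bG|_2^2$ to the second sum.

\subsection{The Green function down to the mean spacing}
Let $\hR=\hG-\bigoplus_eD_{|e|}^{-1}$, which is smoothing by \eqref{schur}. Put $u_n=\max_j|\tr_nU_j|$, so that $\E u_n^2\lesssim n^{-2}$. We have
\[\|\cG-\hG\|\le\|\cR-\hR\|_2+\mathcal O(u_n).\]
Fix a small $\varepsilon>0$. Let $\chi(z)\in[0,1]$ be a smooth function of $\|\cR(z)-\hR(z)\|_2^2$, equal to $1$ when $\|\cR-\hR\|_2\le\varepsilon$ and to $0$ when $\|\cR-\hR\|_2\ge2\varepsilon$. On its support $\|\cG\|+\mu\lesssim1$.

\begin{prop}\label{local}
Let $z=E+\ii\eta$, with $\eta\ge1/n$ small enough. Then
\[\E\big[\chi^2\big(\|\cR-\hR\|_2^2+\|\cG-\hG\|^2\big)\big]\lesssim(n\eta)^{-2}.\]
Moreover, for $W\geq1$,
\[\limsup_{n\to+\infty}\Prob\big(\chi(E+\ii W/n)\ne1\big)\lesssim W^{-2}.\]
\end{prop}
\begin{proof}
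Put $\cD'_e=[P_e,\cR]+\cG J_e\cG=\cD_e(\cG)+\mathcal O(u_n)$. On the support of $\chi$, \eqref{rule} and Lemma \ref{bounds} give $\|\Div\bR-\cD_e'\|_2\lesssim(n\eta)^{-1}$. Apply \eqref{ibp} to the entries of $\bR$, with $F$ the conjugate entries of $\chi^2\cD'_e$, and sum. By \eqref{grad},
\[\E\chi^2\|\cD_e'\|_2^2\lesssim\frac{\E\chi^2\|\cD'_e\|_2}{n\eta}+\frac1n\Big(\frac1{n\eta^3}\cdot\frac1{n\eta}\Big)^{1/2}.\]
Hence $\E\chi^2\|\cD_e'\|_2^2\lesssim(n\eta)^{-2}$.

On the support of $\chi$ we have $\|\cG-\hG\|\lesssim\max_e\|\cD_e'\|_2+u_n$. This follows from Lemma \ref{stab} if $u_n$ is small, and it is trivial otherwise. The same bound holds for $\|\cR-\hR\|_2$, thanks to the identities
\[[P_e,\cR]=\cD'_e-\cG J_e\cG,\qquad\cR_{ee}=-D_{|e|}^{-1}\big((K\cG)_{ee}+(K\cG)_{-e,-e}\big).\]
The second one comes from \eqref{lin}, and both hold for $\hR$, with $\cD_e'=0$. This proves the first estimate.

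Now fix $\eta_0$ small and $z_0=E+\ii\eta_0$. The restriction of $\Lambda(z_0)$ to $\mathcal V$ is a polynomial in the $U_j^{\pm1}$ with operator coefficients. Its inverse is bounded uniformly over all unitary tuples. So $\bG(z_0)$ is a uniform limit of such polynomials. The normalized trace of a nontrivial word in the $U_j$ tends to $0$ in probability, by asymptotic freeness \cite{CS}. Hence $\cG(z_0)\to\hG(z_0)$ in probability. The entries of $\cR(z_0)$ decay rapidly, uniformly in $n$, so $\|\cR(z_0)-\hR(z_0)\|_2\to0$ in probability.

Put $\eta_j=(1-c)^j\eta_0$, and let $\mathcal A_j$ be the event $\|\cR-\hR\|_2\le\varepsilon/2$ at $E+\ii\eta_j$. The function $\eta\,\mu(E+\ii\eta)$ is increasing. So by Lemma \ref{bounds}(ii), if $c$ is small, then $\mathcal A_j$ implies $\chi=1$ on $E+\ii[\eta_{j+1},\eta_j]$. The first estimate gives $\Prob(\mathcal A_j\setminus\mathcal A_{j+1})\lesssim(n\eta_{j+1})^{-2}$. Sum over $j$.
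\end{proof}

\section{Quantum unique ergodicity near a regular energy}\label{sec:que}

Let $\rho=\rho(E)$ and $x_k=n\pi\rho(\lambda_k-E)$. Let $C_{kl}=n\tr_n(\phi_k\phi_l^*)$, an operator on $\h$.

\begin{prop}\label{que}
For every fixed $L$, the number of $k$ with $|x_k|\le L$ is tight, and
\[\max_{|x_k|,|x_l|\le L}\big\|\pi\rho\,C_{kl}-\delta_{kl}\,\cC\big\|\longrightarrow0\quad\text{in probability}.\]
\end{prop}
\begin{proof}
Tightness follows from Proposition \ref{local} and Lemma \ref{bounds}(iii). Let $A$ be a Hermitian operator on $\h$ with finitely many nonzero entries, such that $\tr(A\cC)=0$. Put $A_{kl}=\langle\phi_k,A\phi_l\rangle$. Fix $W$ large, let $\eta=W/n$ and $z=E+\ii\eta$, and define
\[\Xi=\sum_{k,l}\frac{\eta^4|A_{kl}|^2}{|\lambda_k-z|^2|\lambda_l-z|^2},\qquad x=\E[\chi(z)^2\Xi].\]
We will prove that
\begin{equation}\label{goal}\limsup_{n\to+\infty}x\lesssim W^{-1/4}.\end{equation}
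Below, $o(1)$ refers to $n\to+\infty$ with $W$ fixed.

Let $\bG^\sharp$ be $\bG$ or $\bG^*$, and put $\bY^\sharp=\eta\,\bG^\sharp A\bG$ and $\cY^\sharp=\tr_n\bY^\sharp$. Expanding $\im\bG$ gives
\begin{equation}\label{xi}
\frac\Xi W=\frac\eta n\Tr(A\im\bG\,A\im\bG)\le\frac12\sum_\sharp|\tr(A\cY^\sharp)| .
\end{equation}
We now drop $\sharp$ from $\bY$ and $\cY$.

\emph{Step 1: a priori bounds.} On the support of $\chi$, \eqref{hs} and \eqref{weight} give
\[\|\cY\|\lesssim1,\qquad\|\bY\|_2\lesssim\eta^{-1}\sqrt\Xi+\sqrt W.\]
We also need $\cY$ to be small. Let $R=\sqrt W$, and assume in addition that $\chi(E+\ii R\eta)=1$. Split each Green function in $\bY$ according to whether $|\lambda_k-E|\le R\eta$ or not. By \eqref{hs}, the far part satisfies $\|\bG^{\rm far}S\|_2^2\lesssim n/(R\eta)$. So the terms with a far factor contribute $\mathcal O(R^{-1/2})$ to $\|\cY\|$.

There are $\mathcal O(RW)$ near eigenvalues. For unit vectors $f,f'\in\h$, Bessel's inequality in $l$ gives
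\[\sum_{k,l\ {\rm near}}|\langle f,C_{kl}f'\rangle|^2\lesssim RW.\]
By Cauchy--Schwarz, the remaining term is $\mathcal O((R\Xi/W)^{1/2})$. The extra assumption fails with probability $\mathcal O(W^{-2})+o(1)$. Therefore
\begin{equation}\label{ysmall}\E\chi^2\|\cY\|^2\lesssim W^{-1/2}(1+x)+o(1).\end{equation}

\emph{Step 2: a linear equation.} By \eqref{deriv},
\[\partial_a\bY=[P_e\xi_a,\bY]+\bG^\sharp J_e^\sharp\xi_a\bY+\bY J_e\xi_a\bG-\eta\,\bG^\sharp[P_e,A]\xi_a\bG,\]
where $J_e^\sharp$ is $J_e(z)$ or $J_e(\bar z)$. Apply \eqref{ibp} with $F=\chi^2$, and test against unit vectors of $\h$. The terms containing $\vee$ in \eqref{rule} are
\[\lesssim n^{-2}(n/\eta)^{1/2}\|\bY\|_2+o(1)\lesssim\sqrt\Xi\,W^{-3/2}+o(1).\]
By \eqref{grad}, the right-hand side of \eqref{ibp} is $\lesssim\sqrt x\,W^{-5/2}+o(1)$. The last term of $\partial_a\bY$ contributes $o(1)$.

Next replace $\cG$ by $\hG=\hG(E)$. By Proposition \ref{local} and \eqref{ysmall}, this costs $\mathcal O(W^{-5/4}(1+\sqrt x))+o(1)$. So the deterministic operator $\overline\cY=\E[\chi^2\cY]$ satisfies
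\[[P_e,\overline\cY]+\hG^\sharp J_e\overline\cY+\overline\cY J_e\hG=\mathcal O(\delta),\qquad\delta=W^{-5/4}(1+\sqrt x)+o(1).\]
Write $\overline\cY=\hG^\sharp Z\hG$. We have $\hG^\sharp P_e(\hG^\sharp)^{-1}=P_e+\hG^\sharp J_e$ and $\hG^{-1}P_e\hG=P_e-J_e\hG$. So the left-hand side equals $\hG^\sharp[P_e,Z]\hG$. Hence $Z=\bigoplus_eZ_e+\mathcal O(\delta)$.

\emph{Step 3: the transfer operators.} The relations \eqref{glue} give
\[\overline\cY_{ee}=\overline\cY_{-e,-e},\qquad(\overline\cY\Lambda)_{ee}+(\overline\cY\Lambda)_{-e,-e}=o(1).\]
Up to $\mathcal O(\delta)$ we have $(\overline\cY\Lambda)_{ee}=\hG^\sharp_{ee}Z_e-\overline\cY_{ee}M_e$. Together with \eqref{dyson}, this yields
\[\hG_{ee}^\sharp(Z_e+Z_{-e})\hG_{ee}=\overline\cY_{ee}+\mathcal O(\delta)=\sum_f\hG^\sharp_{ef}Z_f\hG_{fe}+\mathcal O(\delta).\]
This is $(1-\cL)Z=\mathcal O(\delta)$ if $\bG^\sharp=\bG$, and $(1-\cT)Z=\mathcal O(\delta)$ if $\bG^\sharp=\bG^*$. As $E$ is regular, $1-\cL$ is invertible and $1-\cT$ is Fredholm with kernel $\C T$. By \eqref{flux}, in both cases $\overline\cY\in\C\,\cC+\mathcal O(\delta)$. Hence $\tr(A\overline\cY)=\mathcal O(\delta)$.

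The middle expression in \eqref{xi} is a fixed real-linear combination of the two quantities $\tr(A\cY^\sharp)$. Taking expectations, we get $x\lesssim W^{-1/4}(1+\sqrt x)+o(1)$, which proves \eqref{goal}.

\emph{Step 4: conclusion.} Letting $W\to+\infty$, we find that $A_{kl}\to0$ in probability, uniformly for $|x_k|,|x_l|\le L$. This holds for every $A$ as above, and the entries of $C_{kl}$ decay rapidly by Lemma \ref{bounds}(iii). So $C_{kl}=c_{kl}\,\cC+o(1)$ in trace norm, for some scalars $c_{kl}$. Orthonormality of the $\psi_k$ gives $\tr(QC_{kl})=\delta_{kl}+o(1)$. By \eqref{dos}, $\pi\rho\,c_{kl}=\delta_{kl}+o(1)$.
\end{proof}

\section{Convergence to the sine process}\label{sec:loop}

\subsection{The characterization by loop equations}
A Nevanlinna function $s:\C_+\to\overline{\C_+}$ is \emph{particle-generated} if its representing measure is a locally finite sum of unit masses. We extend it by $s(\bar w)=\overline{s(w)}$, and put
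\[t(w,w')=\partial_{w'}\frac{s(w)-s(w')}{w-w'} .\]

\begin{thm}[{Bourgade--Huang \cite[Theorem 1.5]{BH}}]\label{bh}
Let $\beta>0$ be rational. Let $s$ be a random particle-generated Nevanlinna function whose values have moments of all orders. Assume that for all $p\ge0$ and all nonreal $w,w_1,\dots,w_p$,
\[\E\Big[\Big(\frac{2-\beta}\beta s'(w)+s(w)^2+1\Big)\prod_js(w_j)\Big]+\frac2\beta\sum_j\E\Big[t(w,w_j)\prod_{l\ne j}s(w_l)\Big]=0 .\]
Then the poles of $s$ form the $\mathrm{Sine}_\beta$ process with intensity $1/\pi$.
\end{thm}

\subsection{The microscopic limit}
Put $z_w=E+w/(n\pi\rho)$, so that $\cG(z_w)=\pi\rho\sum_kC_{kk}/(x_k-w)$. Define
\[s_n(w)=\ii+\frac{\tr\big(S(\cG(z_w)-\hG(E))S\big)}{\tr(S\cC S)}.\]
This is a Nevanlinna function. Its atoms are at the $x_k$, and by Proposition \ref{que} their weights tend to $1$ on bounded sets. By Proposition \ref{local}, if $n\to+\infty$ and then $L\to+\infty$, we have $\cG(z_{\ii L})\to\hG(E)$ in probability. Hence $(s_n)$ is tight for locally uniform convergence.

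Pass to a subsequence along which $s_n$ converges in distribution to some $s$. Then $s$ is particle-generated, and $\sum_k\delta_{x_k}$ converges jointly to its measure. Since $s(\ii L)\to\ii$ in probability, $s$ has no linear term. So, summing over the poles $x$ of $s$,
\[s'(w)=\sum_x\frac1{(x-w)^2},\qquad t(w,w')=\sum_x\frac1{(x-w')^2(x-w)}.\]

We will use the tail bound
\begin{equation}\label{tail}
\sum_{|x_k|>L}\frac{\|S\phi_k\|^2}{x_k^2}\lesssim\frac{\mu(z_{\ii L})}L .
\end{equation}
First, for fixed $w$,
\begin{equation}\label{line}
\big\|S\big(\cG(z_w)-\cG_{s_n(w)}\big)S\big\|_2\longrightarrow0\quad\text{in probability},
\end{equation}
with $\cG_s$ as in Corollary \ref{nonzero}. Indeed, the operator inside the norm is small at $w=\ii L$ when $L$ is large. The difference of its values at $w$ and at $\ii L$ is an absolutely convergent sum over $k$. Its terms tend to $0$ by Proposition \ref{que}, and its tail is controlled by \eqref{tail}.

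Second, write $\bG(w)$ for $\bG(z_w)$. Jointly with the convergence of $s_n$, we have
\begin{equation}\label{wick}
\begin{aligned}
n^{-2}\Tr\big(\bG_{\alpha\gamma}(w)\bG_{\delta\nu}(w)\big)&\longrightarrow\cC_{\delta\gamma}\,\cC_{\alpha\nu}\,s'(w),\\
n^{-3}\Tr\big(\bG_{\delta\alpha}(w')\bG_{\alpha\gamma}(w')\bG_{\sigma\nu}(w)\big)&\longrightarrow\cC_{\alpha\alpha}\,\cC_{\sigma\gamma}\,\cC_{\delta\nu}\,t(w,w').
\end{aligned}
\end{equation}
To see this, restrict each Green function to the $k$ with $|x_k|\le L$. The traces become finite sums of products of entries of the $C_{kl}$, to which Proposition \ref{que} applies. By \eqref{hs} and \eqref{tail}, the discarded part of $n^{-1}\bG S$ has Hilbert--Schmidt norm $\mathcal O(L^{-1/2})$, with probability close to one. The same bounds allow us to sum \eqref{wick} against rapidly decaying arrays, and against $S_{\alpha\alpha}^2$.

\subsection{The loop equations}
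\begin{prop}\label{loop}
Let $w_1,\dots,w_p\in\C_+$ and $f\in C_c^1(\C^p)$, and write $f$ for $f(s(w_1),\dots,s(w_p))$. For every nonreal $w$,
\begin{equation}\label{loopeq}
\E\big[(s(w)^2+1+\kappa s'(w))f\big]+(1+\kappa^2)\sum_j\E\big[t(w,w_j)\partial_jf+t(w,\bar w_j)\bar\partial_jf\big]=0 .
\end{equation}
\end{prop}
\begin{proof}
By Corollary \ref{nonzero}, we can choose $e,\sigma,\nu$ such that $b=(\cC J_e\cC)_{\sigma\nu}\ne0$. Apply \eqref{ibp} to the block $\bG_{\sigma\nu}(w)$, with
\[F=f(s_n(w_1),\dots,s_n(w_p))\,\chi_n .\]
Here $\chi_n$ is a smooth cutoff in the square of the norm \eqref{line} at $w_1$, equal to $1$ near zero. With probability tending to one, $\chi_n=1$ and $\partial_a\chi_n=0$. On the support of $F$, the operator $S\cG(z_{w_1})S$ is bounded. So are $S\cG S$ and $\mu$ at $z_{w'}$, for any fixed nonreal $w'$. By Lemma \ref{bounds} and \eqref{grad}, all terms of \eqref{ibp} are then bounded uniformly in $n$. It suffices to compute their limits in distribution.

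By \eqref{rule} and \eqref{rev},
\[(\Div\bG)_{\sigma\nu}=\cD_e(\cG)_{\sigma\nu}-\frac\kappa{n^2}\sum_{\gamma,\delta}(J_e)_{\gamma\delta}\Tr(\bG_{\gamma\sigma}\bG_{\delta\nu})+\mathcal O(n^{-1}).\]
The first term tends to $(s(w)^2+1)b$, by \eqref{line} and Corollary \ref{nonzero}. The operator $\cC$ is symmetric and $J_e$ is antisymmetric. So by \eqref{wick}, the second term tends to $\kappa s'(w)b$.

The commutator in \eqref{deriv} does not contribute to $\partial_as_n$, since $S$ commutes with $P_e$. Thus $\partial_as_n(w')=n^{-1}\Tr(\xi_a\mathsf M)$, where
\[\mathsf M=\frac1{\tr(S\cC S)}\sum_{\alpha,\gamma,\delta}S_{\alpha\alpha}^2(J_e)_{\gamma\delta}\,\bG_{\delta\alpha}(w')\bG_{\alpha\gamma}(w').\]
By \eqref{casimir}, \eqref{rev} and \eqref{wick},
\[\frac1n\sum_a\partial_as_n(w')\tr_n\big(\xi_a^*\bG_{\sigma\nu}(w)\big)=\frac{\Tr(\mathsf M\bG_{\sigma\nu})-\kappa^2\Tr(\mathsf M\bG_{\nu\sigma})}{n^3}\longrightarrow(1+\kappa^2)\,t(w,w')\,b .\]
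Apply this with $w'=w_j$ and $w'=\bar w_j$, and divide by $b$.
\end{proof}

\begin{lem}\label{moments}
The variables $s(w)$ have moments of all orders, and \eqref{loopeq} holds for polynomials $f$.
\end{lem}
\begin{proof}
Fix $w\in\C_+$ and put $u=s(w)$. The quantities $s'(w)$, $t(w,w)$ and $t(w,\bar w)$ are $\mathcal O_w(|u|)$. For $q\ge1$ and $0<\epsilon\le1$, take
\[f=\bar u^2h,\qquad h=(1+|u|^2)^q(1+\epsilon|u|^2)^{-q-3}.\]
Then $|\nabla f|\lesssim_q(1+|u|)h$. Truncating $f$ and using dominated convergence shows that \eqref{loopeq} holds for this $f$. It gives $\E|u|^4h\lesssim_{q,w}\E(1+|u|)^3h$. Hence $\E|u|^4h$ is bounded uniformly in $\epsilon$. Let $\epsilon\to0$. Polynomial test functions follow by another truncation.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{spacing}}\label{sec:end}
\begin{proof}[Proof of Theorem \ref{main}]
Item (i) follows from Theorem \ref{generic}, Proposition \ref{flat} and \eqref{dos}.

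For $\beta=1,2$ we have $\kappa=(2-\beta)/\beta$ and $1+\kappa^2=2/\beta$. So $s$ satisfies the hypotheses of Theorem \ref{bh}. For $\beta=4$ all multiplicities are even. Then $w\mapsto s(2w)$ is particle-generated, with one particle at $x/2$ for each doublet at $x$. This change of variable divides the coefficient $\kappa=-1$ by $2$, and the coefficient $1+\kappa^2=2$ by $4$. We obtain the loop equations with $\beta=4$.

In all cases, every subsequential limit of $\sum_k\delta_{N\pi\rho(\lambda_k-E)}$ is $\mathrm{Sine}_\beta$ with intensity $1/\pi$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{spacing}]
First, the number of $\lambda_k\in I$ is $(1+o(1))N\int_I\rho$ in probability. Indeed, let $\varphi$ be even with compactly supported Fourier transform. By finite propagation speed, $n^{-1}\Tr\varphi(\sqrt{\Delta_U})$ is a finite combination of normalized traces of words in the $U_j$. Asymptotic freeness then gives the convergence of the density of states.

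Let $h\ge0$ be continuous with compact support. For $E\in I$, put
\[Z_n(E)=\frac1L\sum_{0\le N\rho(E)(\lambda_k-E)\le L}h\big(N\rho(E)(\lambda_{k+1}-\lambda_k)\big).\]
The sine processes are simple and ergodic. So by Theorem \ref{main},
\[\lim_{n\to+\infty}\E\Big(\int h\,\mathrm dp_\beta-Z_n(E)\Big)_+=\epsilon(L),\]
where $\epsilon(L)$ does not depend on $E$ and tends to $0$ as $L\to+\infty$. Integrate against $\rho(E)\,\mathrm dE$ over a compact interval in the interior of $I$. Each $k$ is counted with total weight at most $(1+o(1))/N$.

It follows that the average in the statement is at least $\int h\,\mathrm dp_\beta-o(1)$ in probability. The empirical spacing distributions and $p_\beta$ are probability measures. So these lower bounds, for all such $h$, imply weak convergence in probability.
\end{proof}

\end{document}
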